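\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]

\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\vc}[1]{\mathbf{#1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vU}{\vc{U}}
\newcommand{\vV}{\vc{V}}
\newcommand{\vW}{\vc{W}}
\newcommand{\vY}{\vc{Y}}
\newcommand{\vn}{\vc{n}}
\newcommand{\vj}{\vc{j}}
\newcommand{\vw}{\vc{w}}
\newcommand{\vph}{\boldsymbol{\varphi}}
\newcommand{\vps}{\boldsymbol{\psi}}
\newcommand{\vPs}{\boldsymbol{\Psi}}
\newcommand{\vb}{\boldsymbol{\beta}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\dx}{\,{\rm d}x}
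\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dS}{\,{\rm dS}_x}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}

\title{Weak solutions to the compressible Navier--Stokes system with degenerate viscosity and Navier slip in bounded and time dependent domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the barotropic Navier--Stokes system with viscosity proportional to the density, which contains the viscous shallow water equations. We prove that weak solutions exist globally in time in every smooth bounded domain of $\R^2$ or $\R^3$, fixed or moving in a prescribed way, under Navier's slip condition with positive friction. The data may be large and contain vacuum, and the adiabatic exponent $\gamma>1$ is arbitrary. No drag, capillarity, boundary condition on the density or restriction on the curvature is needed. The proof penalizes the normal velocity and lets the density and the viscosity vanish outside the fluid. These two approximations are matched so that their singular contributions to the Bresch--Desjardins entropy cancel.
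\end{abstract}

\medskip
{\bf Keywords:} compressible Navier--Stokes equations, degenerate viscosity, shallow water equations, slip boundary conditions, penalization

\section{Introduction}

The density $\vr$ and the velocity $\vu$ of a barotropic viscous fluid in dimension $d\in\{2,3\}$ obey
\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\Div\mathbb S.\label{i2}
\end{gather}
We are interested in a viscous stress that degenerates at vacuum:
\begin{equation}\label{i3}
\mathbb S=2\mu\vr\,\DD\vu,\qquad \DD\vu=\tfrac12(\nabla\vu+\nabla^t\vu),\qquad p(\vr)=a\vr^\gamma .
\end{equation}
For $d=\gamma=2$ this is a viscous shallow water model, with $\vr$ the depth of the layer.

The fluid fills a container whose wall moves with a given velocity $\vV$. Writing $\vc X(t,\cdot)$ for the flow of $\vV$, we put
\[
\Omega_t=\vc X(t,\Omega_0),\qquad \Gamma_t=\partial\Omega_t,\qquad Q_T=\{(t,x)\ |\ 0<t<T,\ x\in\Omega_t\}.
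\]
The case $\vV=0$ of a fixed container is of primary interest. The wall, with outer normal $\vn$, is impermeable and exerts Navier's friction:
\begin{equation}\label{i4}
\vr(\vu-\vV)\cdot\vn=0,\qquad [\mathbb S\vn]_{\rm tan}+\zeta\vr\,[\vu-\vV]_{\rm tan}=0\qquad\mbox{on }\Gamma_t .
\end{equation}
The friction carries the same factor $\vr$ as the viscosity, so the slip length $\mu/\zeta$ does not depend on the density. The initial state is
\begin{equation}\label{i5}
\vr(0,\cdot)=\vr_0,\qquad (\vr\vu)(0,\cdot)=\vr_0\vu_0\qquad\mbox{in }\Omega_0 .
\end{equation}

Our aim is to construct \emph{global weak solutions} of \eqref{i1}--\eqref{i5} for large data. The theory of Lions \cite{Li} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} requires a non-degenerate viscosity. For \eqref{i3}, Bresch and Desjardins \cite{BD} discovered an additional entropy that controls $\nabla\sqrt\vr$, and Mellet and Vasseur \cite{MV} proved sequential stability. Existence was obtained by Vasseur and Yu \cite{VY} and by Li and Xin \cite{LX}. Lacroix-Violet and Vasseur \cite{LV} covered all $\gamma>1$ by renormalizing the velocity, and Bresch, Vasseur and Yu \cite{BVY} treated nonlinear viscosity laws. All these results concern the torus or the whole space.

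Much less is known in the presence of a wall. Bresch, Desjardins and G\'erard-Varet \cite{BDG} considered Dirichlet and Navier conditions, with a turbulent drag term in \eqref{i2} and under constraints on the density at the boundary or on the curvature. An extra condition $\nabla\vr\times\vn=0$ is still part of the notion of solution in recent work, see \cite{TWZ}. Spherically symmetric solutions were constructed by Guo, Jiu and Xin \cite{GJX}. To our knowledge, existence for the unmodified system in a general bounded domain has remained open. There are two obstacles. The entropy of \cite{BD} comes from the multiplier $\nabla\log\vr$, which satisfies no boundary condition. Moreover, the known approximation schemes rely on integrations by parts that produce further boundary terms.

We remove the boundary by the method that Kreml, M\'acha, Ne\v casov\'a and Wr\'oblewska-Kami\'nska \cite{KMNW} used for the Navier--Stokes--Fourier system with constant viscosity, following Feireisl et al.\ \cite{FKNNS} and Stokes and Carey \cite{SC}. There the equations are solved in a larger fixed domain, the term
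\begin{equation}\label{i6}
\frac1\ep\int_0^T\!\!\int_{\Gamma_t}(\vu-\vV)\cdot\vn\ \vph\cdot\vn\dS\dt
\end{equation}
is added to the momentum balance, and both the density and the viscosity are made to vanish in the solid part. This cannot be done literally here, since a density that jumps to zero has infinite Bresch--Desjardins entropy. We adapt the method in five steps.

\begin{enumerate}
\item We work on a torus and multiply the density, and thus the viscosity, by a weight $m=\exp(-\Phi)$. It equals one in the fluid and decays on the scale $\ep$ in the solid. Weights of this kind are familiar from diffuse domain methods \cite{LLRV}.

\item The weight brings the Hessian of $\Phi$ into the entropy balance. Its normal part has size $\ep^{-2}$ in a layer of width $\ep$. We use \emph{this same function} as the coefficient of a penalty of type \eqref{i6}, and the two singular terms cancel.

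\item The remaining curvature and friction terms involve only tangential derivatives of $\vr$. An integration by parts turns them into harmless volume integrals.

\item We solve the penalized problem by a Galerkin method in the density and the momentum. These variables were used by Egger \cite{Eg} to preserve the energy balance in a numerical scheme. With trigonometric polynomials they preserve the Bresch--Desjardins identity as well.

\item We let $\ep\to0$ in a renormalized momentum equation, in the spirit of \cite{VY,LV}. The truncation is radial in the relative velocity, which makes it compatible with the penalty.
\end{enumerate}

Section \ref{m} contains the notion of solution and the main theorem. The penalized problem is solved in Section \ref{p}, and the limits are taken in Section \ref{s}. Section \ref{d} comments on the scope of the result.

\section{Preliminaries}\label{m}

We use the conventions $(\nabla\vu)_{il}=\partial_lu_i$ and $(\Div\mathbb M)_i=\partial_lM_{il}$. The symmetric part of a matrix $\mathbb M$ is $\mathbb M^s$, and $\mathbb A\vu=\nabla\vu-\DD\vu$.

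\subsection{Hypotheses}

{\it Hypotheses on the domain:}
\begin{equation}\label{h1}
\Omega_0\subset\R^d\mbox{ is a bounded domain of class }C^\infty,\qquad \vV\in C_c^\infty([0,T]\times\R^d;\R^d).
\end{equation}
{\it Hypotheses on the coefficients:}
\begin{equation}\label{h2}
\mu>0,\qquad a>0,\qquad \gamma>1,\qquad \zeta\in C^\infty([0,T]\times\R^d),\quad \zeta\ge\underline\zeta>0 .
\end{equation}
{\it Hypotheses on the initial data:}
\begin{equation}\label{h3}
0\le\vr_0\in L^\gamma(\Omega_0),\qquad \sqrt{\vr_0}\in H^1(\Omega_0),\qquad \sqrt{\vr_0}\,\vu_0\in L^2(\Omega_0;\R^d).
\end{equation}
The pressure potential is $P(\vr)=a\vr^\gamma/(\gamma-1)$.

\subsection{Weak formulation, main result}

We look for $\vr\ge0$ and a measurable $\vu$ such that
\begin{equation}\label{m1}
\vr^{\gamma/2},\ \nabla\sqrt\vr,\ \sqrt\vr\,\vu\in L^\infty(0,T;L^2(\Omega_t)),\qquad \nabla\vr^{\gamma/2}\in L^2(Q_T).
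\end{equation}
As in \cite{LV}, the role of $\sqrt\vr\,\nabla\vu$ is played by a matrix field $\TT\in L^2(Q_T)$ that vanishes on $\{\vr=0\}$ and satisfies
\begin{equation}\label{m2}
\nabla(\vr\vu)=\sqrt\vr\,\TT+2\sqrt\vr\,\vu\otimes\nabla\sqrt\vr\qquad\mbox{in }\mathcal D'(Q_T).
\end{equation}
In particular, $\vr$ and $\vr\vu$ belong to $L^2(0,T;W^{1,1}(\Omega_t))$ and have traces. Impermeability means that
\begin{equation}\label{m3}
(\vr\vu-\vr\vV)\cdot\vn=0\quad\mbox{on }\Gamma_t\mbox{ for a.a. }t .
\end{equation}
The equation of continuity takes the form
\begin{equation}\label{m4}
\int_0^T\!\!\int_{\Omega_t}(\vr\,\partial_t\varphi+\vr\vu\cdot\nabla\varphi)\dx\dt+\int_{\Omega_0}\vr_0\varphi(0,\cdot)\dx=0
\end{equation}
for all $\varphi\in C_c^\infty([0,T)\times\R^d)$. The momentum equation and the friction law are expressed by
\begin{multline}\label{m5}
\int_0^T\!\!\int_{\Omega_t}\Big(\vr\vu\cdot\partial_t\vph+\vr\vu\otimes\vu:\nabla\vph+p(\vr)\Div\vph-2\mu\sqrt\vr\,\TT^s:\nabla\vph\Big)\dx\dt\\
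-\int_0^T\!\!\int_{\Gamma_t}\zeta(\vr\vu-\vr\vV)\cdot\vph\dS\dt+\int_{\Omega_0}\vr_0\vu_0\cdot\vph(0,\cdot)\dx=0
\end{multline}
for all test functions
\begin{equation}\label{m6}
\vph\in C_c^\infty([0,T)\times\R^d;\R^d),\qquad \vph\cdot\vn=0\mbox{ on }\Gamma_t\mbox{ for all }t .
\end{equation}

\begin{Definition}\label{D1}
A pair $(\vr,\vu)$ is a \emph{weak solution} of \eqref{i1}--\eqref{i5} if
\begin{itemize}
\item it belongs to the class \eqref{m1}, and \eqref{m2} holds for some $\TT$ as above;
\item it satisfies \eqref{m3}, \eqref{m4} and \eqref{m5}.
\end{itemize}
\end{Definition}

\begin{Theorem}\label{T1}
Let $d\in\{2,3\}$, let $T>0$ be arbitrary, and assume \eqref{h1}--\eqref{h3}. Then problem \eqref{i1}--\eqref{i5} has a weak solution on $(0,T)$ in the sense of Definition \ref{D1}.

If $\vV=0$, this solution also satisfies, for a.a.\ $\tau\in(0,T)$,
\begin{multline}\label{m7}
\int_{\Omega_0}\Big(\frac12\vr|\vu|^2+P(\vr)\Big)(\tau,\cdot)\dx+2\mu\int_0^\tau\!\!\int_{\Omega_0}|\TT^s|^2\dx\dt+\int_0^\tau\!\!\int_{\Gamma_0}\zeta\frac{|\vr\vu|^2}{\vr}\dS\dt\\
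\le\int_{\Omega_0}\Big(\frac12\vr_0|\vu_0|^2+P(\vr_0)\Big)\dx ,
\end{multline}
where the quotient of traces is read with the convention $0/0=0$.
\end{Theorem}

The proof does not use the existence theorems quoted above. Besides standard facts on Sobolev spaces, it uses the Aubin--Lions--Simon lemma \cite[Corollary 4]{Si}. Let $E_0\subset E\subset E_1$ be Banach spaces, the first embedding being compact. A set bounded in $L^q(I;E_0)$, $q<\infty$, with time derivatives bounded in $L^1(I;E_1)$ is precompact in $L^q(I;E)$. A set bounded in $L^\infty(I;E_0)$ with time derivatives bounded in $L^2(I;E_1)$ is precompact in $C(\overline I;E)$.

\section{Penalization}\label{p}

Replacing $t$ by $2\mu t$ and $\vu$ by $\vu/(2\mu)$, and rescaling $a$, $\zeta$, $\vV$ accordingly, we may assume $2\mu=1$. Constants $c,C$ are independent of all approximation parameters unless a subscript indicates otherwise.

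\subsection{Penalized problem -- weak formulation}

Let $s(t,\cdot)$ be the signed distance to $\Gamma_t$, negative in $\Omega_t$. Fix $r_0\in(0,1)$ such that $s$ is smooth on $\{|s|<4r_0\}$. The reference domain $B$ is a flat torus whose open periodicity cell contains all the sets $\{s(t,\cdot)\le4r_0\}$. We modify $\vV$, $\zeta$ and the test functions outside these sets so that they become periodic. Multiplying by a cut-off function, we obtain smooth fields $\vn,\vW$ on $[0,T]\times B$ with
\[
\vn=\nabla s,\qquad \vW=-\partial_ts\,\nabla s\qquad\mbox{on }\{|s|\le3r_0\}.
\]
Then $\vW\cdot\vn=\vV\cdot\vn$ on $\Gamma_t$, and $\vW=0$ if $\vV=0$. Put $\Pi=\mathbb I-\vn\otimes\vn$. On $\{|s|\le3r_0\}$ we have
\begin{equation}\label{p0}
|\vn|=1,\qquad (\nabla\vn)\vn=0,\qquad \Pi\vW=0,\qquad \partial_ts+\vW\cdot\nabla s=0 .
\end{equation}

Choose smooth monotone functions $\xi,\eta$ with $\xi=0$ on $(-\infty,0]$, $\xi=1$ on $[1,\infty)$, $\eta=1$ on $(-\infty,r_0]$ and $\eta=0$ on $[2r_0,\infty)$. For $0<\ep<r_0$ define
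\begin{gather*}
\Phi=\frac1\ep\int_0^s\xi\Big(\frac z\ep\Big)\eta(z)\,{\rm d}z,\qquad m=\exp(-\Phi),\\
b=\frac1\ep\,\xi\Big(\frac s\ep\Big)\eta(s),\qquad k=\frac1{\ep^2}\,\xi'\Big(\frac s\ep\Big),\qquad e=\frac1\ep\,\eta'(s).
\end{gather*}
These functions are smooth on $[0,T]\times B$. We have $b,k\ge0\ge e$, and $b$, $k$, $e$ are supported in $\{0\le s\le2r_0\}$, $\{0\le s\le\ep\}$, $\{r_0\le s\le2r_0\}$, respectively. Moreover,
\begin{gather}
\nabla\Phi=b\vn,\qquad \nabla b=(k+e)\vn,\qquad (\partial_t+\vW\cdot\nabla)\Phi=(\partial_t+\vW\cdot\nabla)b=0,\label{p1}\\
m=1\mbox{ in }Q_T,\qquad \int_{B\setminus\Omega_t}m\dx\le C\ep,\qquad m\le\exp(1-r_0/\ep)\mbox{ on }\{s\ge r_0\}.\label{p2}
\end{gather}
The measure $mb\dx$ replaces the surface measure. Indeed, $\nabla m=-mb\vn$ gives
\begin{equation}\label{p3}
\int_Bmb\,G\dx=\int_Bm\Div(G\vn)\dx\qquad\mbox{for all }G\in W^{1,1}(B).
\end{equation}

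For a density $\vr>0$ and a velocity $\vu$ on $(0,T)\times B$ we write
\[
\sigma=m\vr,\qquad \vj=\sigma\vu,\qquad \vU=\vu-\vW,\qquad \vY=\Pi(\vu-\vV),\qquad \vw=\nabla\log\vr,\qquad D_t=\partial_t+\vu\cdot\nabla .
\]
The \emph{penalty and friction force} is
\[
\vc F=k(\vU\cdot\vn)\vn+\zeta b\vY .
\]
For $\delta\in(0,1)$ we introduce the \emph{artificial pressure}
\[
P_\delta(\vr)=P(\vr)+\delta(\vr^{100}+\vr^{-100}),\qquad p_\delta=\vr P_\delta'-P_\delta ,
\]
and note that $|p_\delta|\le CP_\delta$. The penalized system reads
\begin{gather}
\partial_t\sigma+\Div\vj=0,\label{p4}\\
\vc R:=D_t\vu+\frac1\vr\nabla p_\delta(\vr)-\frac1\sigma\Div(\sigma\DD\vu)+\vc F-\delta\Delta\vj-\delta\nabla\Delta\sigma=0 .\label{p5}
\end{gather}
By \eqref{p1}, equation \eqref{p4} is equivalent to
\begin{equation}\label{p6}
D_t\vr=-\vr(\Div\vu-D_t\Phi),\qquad\mbox{where }D_t\Phi=b\,\vU\cdot\vn .
\end{equation}

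To define the initial data, extend $\sqrt{\vr_0}$ to a non-negative function in $H^1(B)\cap L^{2\gamma}(B)$. Approximate it in this space, as $\ep\to0$, by smooth positive functions $\sqrt{\vr_{0,\ep}}$. Then choose smooth $\vu_{0,\ep}$ such that $\sqrt{\vr_{0,\ep}}\,\vu_{0,\ep}\to1_{\Omega_0}\sqrt{\vr_0}\,\vu_0$ in $L^2(B)$. Put $\sigma_{0,\ep}=m(0,\cdot)\vr_{0,\ep}$ and $\vj_{0,\ep}=\sigma_{0,\ep}\vu_{0,\ep}$. The masses $\int_B\sigma_{0,\ep}\dx$ are bounded by a constant $M$. We always take $\delta$ so small that
\begin{equation}\label{p7}
\delta\le\ep^4,\qquad \delta\int_B\big(|\nabla\sigma_{0,\ep}|^2+\vr_{0,\ep}^{100}+\vr_{0,\ep}^{-100}\big)\dx\le\ep .
\end{equation}

In this section $L^qE$ stands for $L^q(0,T;E(B))$, and $L^q$ alone for $L^q((0,T)\times B)$. Solutions are sought in the class
\begin{equation}\label{p8}
\begin{gathered}
\sigma\in L^\infty H^1\cap L^2H^2,\qquad \vr^{\gamma/2},\ \vr^{50},\ \vr^{-50}\in L^\infty L^2\cap L^2H^1,\\
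\sqrt\sigma\,\vu\in L^\infty L^2,\qquad \sqrt\sigma\,\nabla\vu\in L^2,\qquad \vj\in L^2H^1 .
\end{gathered}
\end{equation}
For $d\le3$ we have $L^\infty L^2\cap L^2H^1\subset L^{10/3}$ and $L^\infty L^{3/2}\cap L^2H^1\subset L^3$. Since $\sigma^{\pm1}\in L^\infty L^{100}$, H\"older's inequality yields
\begin{equation}\label{p9}
\begin{gathered}
\nabla\sigma\in L^{10/3},\qquad \vj\in L^3,\qquad \vu\in L^{20/7}\cap L^\infty L^{3/2},\qquad \nabla\vu\in L^{100/51},\\
p_\delta(\vr)\in L^{5/3},\qquad \nabla p_\delta(\vr)\in L^{5/4}.
\end{gathered}
\end{equation}
Hence $\vc R=\partial_t\vu-\Div\GG+\vc g$ is a distribution, where
\begin{equation}\label{p10}
\begin{gathered}
\GG=\DD\vu+\delta\nabla\vj+\delta\Delta\sigma\,\mathbb I\in L^{100/51},\\
\vc g=\vu\cdot\nabla\vu+\vr^{-1}\nabla p_\delta(\vr)-\sigma^{-1}\DD\vu\,\nabla\sigma+\vc F\in L^{8/7}.
\end{gathered}
\end{equation}
For fixed $\ep$, the norms in \eqref{p9} and \eqref{p10} are controlled by those in \eqref{p8}.

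\begin{Definition}
A pair $(\vr,\vu)$ is a \emph{solution of the penalized problem} if
\begin{itemize}
\item $\vr>0$ a.e., \eqref{p8} holds, and \eqref{p4}, \eqref{p5} are satisfied in $\mathcal D'((0,T)\times B)$;
\item $\sigma\in C([0,T];L^2(B))$ and $\vj\in C_{\rm weak}([0,T];L^1(B))$, with initial values $\sigma_{0,\ep}$ and $\vj_{0,\ep}$.
\end{itemize}
\end{Definition}

For such a solution, \eqref{p5} may be multiplied by $\sigma$. To see this, multiply by a space-time mollification of $\sigma$ and pass to the limit, using \eqref{p10} together with $\sigma\in L^8$, $\nabla\sigma\in L^{10/3}$ and $\partial_t\sigma,\vu\in L^2$. The result is
\begin{equation}\label{p11}
\partial_t\vj=\Div(\sigma\GG)-\GG\nabla\sigma-\sigma\vc g-\vu\Div\vj ,
\end{equation}
where the last three terms are integrable. Equivalently, for every smooth $\vps$ and every $\tau\in[0,T]$,
\begin{equation}\label{p12}
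\Big[\int_B\vj\cdot\vps\dx\Big]_{t=0}^{t=\tau}=\int_0^\tau\mathcal M(\vps)\dt ,
\end{equation}
with
\begin{align*}
\mathcal M(\vps)&=\int_B\Big(\vj\cdot\partial_t\vps+(\vj\otimes\vu-\sigma\DD\vu):\nabla\vps+p_\delta(\vr)\Div(m\vps)-\sigma\vc F\cdot\vps\Big)\dx+\mathcal A(\vps),\\
\mathcal A(\vps)&=-\delta\int_B(\nabla\vj+\Delta\sigma\,\mathbb I):\nabla(\sigma\vps)\dx .
\end{align*}

Finally, we define the energy and the total dissipation by
\begin{align*}
\mathcal E&=\int_B\Big(\frac12\sigma|\vU|^2+mP_\delta(\vr)+\frac\delta2|\nabla\sigma|^2\Big)\dx,\\
\mathcal D&=\int_B\Big(\sigma|\nabla\vu|^2+\sigma k(\vU\cdot\vn)^2+\sigma b|\vY|^2+mP_\delta''(\vr)|\nabla\vr|^2+\delta|\nabla\vj|^2+\delta|\Delta\sigma|^2\Big)\dx .
\end{align*}

\begin{Theorem}\label{T2}
For every $\ep\in(0,r_0)$ there is $\delta=\delta(\ep)$ satisfying \eqref{p7} for which the penalized problem has a solution with
\begin{equation}\label{p13}
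\operatorname*{ess\,sup}_{t\in(0,T)}\int_B\Big(\sigma\big(1+|\vu|^2+|\vw|^2\big)+m\vr^\gamma\Big)\dx+\int_0^T\mathcal D\dt\le C ,
\end{equation}
where $C$ is independent of $\ep$. If $\vV=0$, then in addition
\begin{equation}\label{p14}
\mathcal E(\tau)+\int_0^\tau\!\!\int_B\sigma\big(|\DD\vu|^2+\zeta b|\vY|^2\big)\dx\dt\le\mathcal E(0)\qquad\mbox{for a.a. }\tau .
\end{equation}
\end{Theorem}

This theorem is proved in the next two subsections.

\subsection{Modified entropy inequality}

We combine the energy with
\[
\mathcal B=\int_B\Big(\sigma\vU\cdot\vw+\frac12\sigma|\vw|^2+\frac\delta2|\nabla\sigma|^2\Big)\dx
\]
and set $\mathcal F=\mathcal E+\kappa\mathcal B$ for some $\kappa\in(0,\frac12]$. This is a weighted form of the $\kappa$-entropy of Bresch, Desjardins and Zatorska \cite{BDZ}. The identity $|\vU|^2+2\kappa\vU\cdot\vw+\kappa|\vw|^2=(1-\kappa)|\vU|^2+\kappa|\vU+\vw|^2$ shows that
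\begin{equation}\label{e0}
\mathcal F\ge c_\kappa\int_B\Big(\sigma|\vU|^2+\sigma|\vw|^2+mP_\delta(\vr)+\delta|\nabla\sigma|^2\Big)\dx .
\end{equation}
In the following estimate, which is the core of the paper, the residual $\vc R$ is not assumed to vanish.

\begin{Proposition}\label{P1}
There are $\kappa\in(0,\frac12]$ and $c,C>0$ independent of $\ep$ and $\delta$, and $C_\ep$ independent of $\delta$, with the following property. If $\sigma>0$ and $\vu$ are smooth, satisfy \eqref{p4}, and $\int_B\sigma\dx\le M$, then
\begin{equation}\label{e1}
\ddt\mathcal F+c\,\mathcal D\le C(1+\mathcal F)+C_\ep\delta+\int_B\sigma\vc R\cdot(\vU+\kappa\vw)\dx .
\end{equation}
\end{Proposition}

\begin{proof}
We repeatedly use $\ddt\int_B\sigma G\dx=\int_B\sigma D_tG\dx$.

\emph{Step 1: the energy.} Equations \eqref{p6} and \eqref{p4} give
\begin{gather*}
\ddt\int_BmP_\delta(\vr)\dx=\int_Bm\nabla p_\delta(\vr)\cdot\vU\dx-\int_Bmp_\delta(\vr)\Div\vW\dx,\\
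\mathcal A(\vu)=-\delta\|\nabla\vj\|_2^2-\frac\delta2\ddt\|\nabla\sigma\|_2^2,\qquad
\mathcal A(\nabla\log\sigma)=-\delta\|\Delta\sigma\|_2^2-\frac\delta2\ddt\|\nabla\sigma\|_2^2 .
\end{gather*}
By \eqref{p0}, $\Pi\vU=\vY+\Pi\vV$ on the support of $b$. Multiplying the definition of $\vc R$ by $\sigma\vU$, we therefore get
\begin{multline}\label{e2}
\ddt\mathcal E+\int_B\Big(\sigma|\DD\vu|^2+\sigma k(\vU\cdot\vn)^2+\zeta\sigma b|\vY|^2+\delta|\nabla\vj|^2\Big)\dx=\int_B\sigma\vc R\cdot\vU\dx-\mathcal A(\vW)\\
+\int_B\Big(\sigma\DD\vu:\nabla\vW-\sigma D_t\vW\cdot\vU-mp_\delta(\vr)\Div\vW-\zeta\sigma b\,\vY\cdot\vV\Big)\dx .
\end{multline}

\emph{Step 2: the entropy.} Divide \eqref{p6} by $\vr$ and take the gradient. Since $\vw=\nabla\log\sigma+\nabla\Phi$, we find with the help of \eqref{p1} that
\begin{equation}\label{e3}
\sigma D_t\vw=-\Div(\sigma\nabla^t\vu)+\sigma D_t\nabla\Phi,\qquad D_t\nabla\Phi=(k+e)(\vU\cdot\vn)\vn+bD_t\vn .
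\end{equation}
Multiply the first identity by $\vU+\vw$, multiply the definition of $\vc R$ by $\sigma\vw$, and add. The terms $\sigma\nabla^t\vu:\nabla\vw$ and $-\sigma\DD\vu:\nabla\vw$ cancel because $\nabla\vw$ is symmetric. As $\nabla^t\vu:\nabla\vu=|\DD\vu|^2-|\mathbb A\vu|^2$, we obtain
\begin{multline}\label{e4}
\ddt\mathcal B+\int_B\Big(\sigma|\mathbb A\vu|^2+mP_\delta''(\vr)|\nabla\vr|^2+\delta|\Delta\sigma|^2\Big)\dx=\int_B\sigma\vc R\cdot\vw\dx+\mathcal A(\nabla\Phi)\\
+\int_B\sigma\Big(|\DD\vu|^2-\nabla^t\vu:\nabla\vW-D_t\vW\cdot\vw\Big)\dx+I_1+I_2 ,
\end{multline}
where
\[
I_1=\int_B\sigma D_t\nabla\Phi\cdot\vU\dx,\qquad I_2=\int_Bm\,(D_t\nabla\Phi-\vc F)\cdot\nabla\vr\dx .
\]

\emph{Step 3: the boundary layer.} On the support of $b$, \eqref{p0} gives
\[
D_t\vn\cdot\vn=0,\qquad D_t\vn=\partial_t\vn+(\nabla\vn)(\vV+\vY).
\]
Since $e\le0$, it follows that
\begin{equation}\label{e5}
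I_1\le\int_B\sigma k(\vU\cdot\vn)^2\dx+C_0\int_B\sigma b\,(1+|\vY|^2)\dx ,
\end{equation}
where $C_0$ depends only on $\vn$ and $\vV$.

In $I_2$ the penalty cancels the term containing $k$:
\[
D_t\nabla\Phi-\vc F=b\vc Z+e(\vU\cdot\vn)\vn,\qquad \vc Z=D_t\vn-\zeta\vY .
\]
The field $\vc Z$ is affine in $\vu$, with smooth coefficients independent of $\ep$, and $\vc Z\cdot\vn=0$ on the support of $b$. Hence the antisymmetric matrix $\mathbb K=\vc Z\otimes\vn-\vn\otimes\vc Z$ satisfies $\mathbb K\nabla m=-mb\vc Z$. As $\mathbb K:\nabla^2\vr=0$, integration by parts yields
\begin{equation}\label{e6}
\int_Bmb\,\vc Z\cdot\nabla\vr\dx=\int_Bm\Div\mathbb K\cdot\nabla\vr\dx\le C\int_B\sigma\big(1+|\vU|+|\nabla\vu|\big)|\vw|\dx .
\end{equation}
The other part of $I_2$ is supported deep in the solid. For any $\lambda\in(0,1)$,
\begin{equation}\label{e7}
\begin{split}
\int_Bme(\vU\cdot\vn)\vn\cdot\nabla\vr\dx&=-\int_B\vr\Div\big(me(\vU\cdot\vn)\vn\big)\dx\le\frac C{\ep^2}\int_{\{s\ge r_0\}}\sigma\big(|\vU|+|\nabla\vU|\big)\dx\\
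&\le\lambda\int_B\sigma\big(|\vU|^2+|\nabla\vU|^2\big)\dx+\frac{C_\lambda}{\ep^4}\int_{\{s\ge r_0\}}\sigma\dx .
\end{split}
\end{equation}
Young's inequality $\ep^{-4}\vr\le\vr^\gamma+\ep^{-4\gamma/(\gamma-1)}$ and the exponential bound in \eqref{p2} give
\begin{equation}\label{e8}
\frac1{\ep^4}\int_{\{s\ge r_0\}}\sigma\dx\le\int_Bm\vr^\gamma\dx+C .
\end{equation}
Finally, \eqref{p3} with $G=\vr$ shows that
\begin{equation}\label{e9}
\int_B\sigma b\dx\le C\int_B\sigma(1+|\vw|)\dx .
\end{equation}

\emph{Step 4: conclusion.} For every $\lambda>0$ we have $\|\sigma\|_{H^1}\le\lambda\|\Delta\sigma\|_2+C_\lambda M$. Therefore, for a fixed smooth field $\vps$ and every $\lambda>0$,
\begin{equation}\label{e10}
|\mathcal A(\vps)|\le C_{\vps}\,\delta\big(\|\nabla\vj\|_2+\|\Delta\sigma\|_2\big)\|\sigma\|_{H^1}\le\lambda\mathcal D+C_{\lambda,\vps}\,\delta .
\end{equation}
Fix $\kappa\in(0,\frac12]$ with $\kappa C_0\le\underline\zeta/2$, add $\kappa$ times \eqref{e4} to \eqref{e2}, and use \eqref{e5}. The quadratic terms in $\nabla\vu$, $\vU\cdot\vn$ and $\vY$, collected on the left, are at least
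\[
\int_B\sigma\Big((1-\kappa)|\DD\vu|^2+\kappa|\mathbb A\vu|^2+(1-\kappa)k(\vU\cdot\vn)^2+\tfrac12\underline\zeta\,b|\vY|^2\Big)\dx .
\]
Together with the other dissipative terms they dominate $2c\mathcal D$ for some $c>0$. By \eqref{e0}, \eqref{e6}--\eqref{e10}, $|p_\delta|\le CP_\delta$ and $|D_t\vW|\le C(1+|\vU|)$, all remaining terms without $\vc R$ add up to at most $c\mathcal D+C(1+\mathcal F)+C_\ep\delta$.
\end{proof}

From now on $\delta=\delta(\ep)$ is fixed so that \eqref{p7} holds and $C_\ep\delta\le1$ in \eqref{e1}.

\subsection{Solvability and uniform bounds}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Step 1: the Galerkin system.} Let $X_N$ be the space of real trigonometric polynomials of degree at most $N$ on $B$. We look for $\sigma(t)\in X_N$ with $\sigma>0$ and $\vj(t)\in X_N^d$ such that, with $\vu=\vj/\sigma$ and $\vr=\sigma/m$,
\begin{equation}\label{g1}
\partial_t\sigma+\Div\vj=0,\qquad \int_B\vc R\cdot\vps\dx=0\quad\mbox{for all }\vps\in X_N^d .
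\end{equation}
The initial values are the Fourier projections of $\sigma_{0,\ep}$ and $\vj_{0,\ep}$. They converge in $C^\infty(B)$, and we take $N$ so large that the first one is positive.

We have $\partial_t\vu=\sigma^{-1}(\partial_t\vj+\vu\Div\vj)$, and $\int_B\sigma^{-1}\vps\cdot\vps'\dx$ is a scalar product on $X_N^d$. Thus \eqref{g1} is a smooth system of ordinary differential equations on the open set $\{\min\sigma>0\}$. It has a local smooth solution, which conserves mass.

Both $\vj$ and $\nabla\sigma$ belong to $X_N^d$, and
\[
\sigma(\vU+\kappa\vw)=\vj+\kappa\nabla\sigma+\sigma\vps_0,\qquad \vps_0=\kappa\nabla\Phi-\vW .
\]
The field $\vps_0$ is smooth and independent of $N$. By \eqref{g1} and integration by parts,
\begin{equation}\label{g2}
\int_B\sigma\vc R\cdot(\vU+\kappa\vw)\dx=\int_B\sigma\vc R\cdot\vps_0\dx=\ddt\int_B\vj\cdot\vps_0\dx-\mathcal M(\vps_0).
\end{equation}
From \eqref{e0} and \eqref{e10} we infer
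\[
|\mathcal M(\vps_0)|\le\frac c2\mathcal D+C_\ep(1+\mathcal F),\qquad \Big|\int_B\vj\cdot\vps_0\dx\Big|\le\frac12\mathcal F+C_\ep .
\]
Consequently, \eqref{e1} and Gronwall's lemma bound $\sup_t\mathcal F+\int\mathcal D\dt$ by a constant that depends on $\ep$ but not on $N$.

In particular, $\sigma$ and $\vj$ stay bounded in $L^1(B)$, hence in every norm on $X_N$. The resulting Lipschitz bound on $\sigma$ and the bound on $\int_B\sigma^{-100}\dx$ keep $\min\sigma$ away from zero, because $100>d$. The solution $(\sigma_N,\vu_N)$ therefore exists on $[0,T]$, and it is bounded in the class \eqref{p8} uniformly in $N$.

\emph{Step 2: the limit $N\to\infty$.} We pass to subsequences without relabelling. Since $\partial_t\sigma_N$ is bounded in $L^2$,
\[
\sigma_N\to\sigma\quad\mbox{in }L^2H^1\cap C([0,T];L^3(B)),\qquad (\sigma_N,\nabla\sigma_N)\to(\sigma,\nabla\sigma)\quad\mbox{a.e.}
\]
By Fatou's lemma, $\sigma>0$ a.e. By \eqref{g1} and \eqref{p10}, each Fourier coefficient of $\vu_N$ is bounded in $W^{1,8/7}(0,T)$ for large $N$, so we may assume that it converges uniformly. The bounds on $\vu_N$ and $\nabla\vu_N$ in \eqref{p9} then give
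\[
\vu_N\to\vu\quad\mbox{in }C_{\rm weak}([0,T];L^{3/2}(B)),\mbox{ in }L^1,\mbox{ and a.e.}
\]
Hence $\vj_N(t)\to\vj(t)=\sigma(t)\vu(t)$ weakly in $L^1(B)$ for every $t$, the limit is weakly continuous, and the initial values are attained.

Every term of $\GG$, of $\vc g$ and of the integrand of $\mathcal M(\vps_0)$ is a product of a.e.\ convergent factors and at most one of the weakly convergent factors $\nabla\vu_N$, $\nabla\vj_N$, $\Delta\sigma_N$. By \eqref{p9}, the reciprocal integrability exponents of the factors add up to less than one. All these terms therefore converge weakly in $L^1$ to the corresponding expressions in $(\sigma,\vu)$. Thus the limit solves the penalized problem.

\emph{Step 3: bounds independent of $\ep$.} Let $\vartheta_N(\tau)$ be the integral of \eqref{g2} over $(0,\tau)$. These functions are bounded uniformly in $N$. Since the limit satisfies \eqref{p12} with $\vps=\vps_0$, Step 2 shows that $\vartheta_N(\tau)\to0$ for every $\tau$. The choice of the data and \eqref{p7} give $\lim_N\mathcal F_N(0)\le C$. Integrating \eqref{e1} and applying Gronwall's lemma again, we get for large $N$
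\[
\mathcal F_N(\tau)+c\int_0^\tau\mathcal D_N\dt\le C\big(1+\|\vartheta_N\|_{L^1(0,T)}\big)+\vartheta_N(\tau),
\]
now with $C$ independent of $\ep$. Fatou's lemma and weak lower semicontinuity yield \eqref{p13}.

If $\vV=0$, then $\vW=0$ and $\sigma_N\vU_N=\vj_N\in X_N^d$. The right-hand side of \eqref{e2} vanishes, and \eqref{p14} follows in the same way.
\end{proof}

\subsection{Renormalized momentum equation}

\begin{Lemma}\label{L1}
Let $(\vr,\vu)$ solve the penalized problem. Let $\chi\in C_c^\infty(0,\infty)$, $\vb\in C_c^\infty(\R^d;\R^d)$ and $\vph\in C_c^\infty([0,T)\times B;\R^d)$. Put $\vPs=\chi(\vr)\vb'(\vU)^t\vph$, where $\vb'$ is the Jacobian matrix. Then
\begin{equation}\label{r1}
\begin{split}
&\int_B\big(\sigma\chi(\vr)\vb(\vU)\cdot\vph\big)(0,\cdot)\dx+\int_0^T\!\!\int_B\sigma\chi(\vr)\vb(\vU)\cdot D_t\vph\dx\dt\\
&\qquad=\int_0^T\!\!\int_B\Big(\sigma\DD\vu:\nabla\vPs+\big(m\nabla p_\delta(\vr)+\sigma D_t\vW+\sigma\vc F\big)\cdot\vPs\Big)\dx\dt\\
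&\qquad\quad+\int_0^T\!\!\int_B\sigma\vr\chi'(\vr)\,\vb(\vU)\cdot\vph\,\big(\Div\vu-b\,\vU\cdot\vn\big)\dx\dt-\int_0^T\mathcal A(\vPs)\dt .
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
The vector $z=(\sigma^2,\vj)$ belongs to $L^2H^1$ by \eqref{p8} and \eqref{p9}. By \eqref{p4} and \eqref{p11} it satisfies
\[
\partial_tz=\Div\mathbb H+f,\qquad \mathbb H=(0,\sigma\GG),\qquad f\in L^1 .
\]
Moreover, $|\mathbb H|\le(1+\sigma)G$ for some $G\in L^2$. Write $\sigma\chi(\vr)\vb(\vU)\cdot\vph=\Theta(t,x,z)$. The function $\Theta$ is smooth, it has compact support in $z\in(0,\infty)\times\R^d$, and $\partial_{\vj}\Theta=\vPs$.

Let the subscript $\lambda$ denote mollification in $x$ with a non-negative kernel. Then $z_\lambda$ is absolutely continuous in time, and
\begin{equation}\label{r2}
\int_B\Theta(0,x,z_\lambda(0))\dx+\int_0^T\!\!\int_B\Big(\Theta_t(t,x,z_\lambda)+\Theta_z(t,x,z_\lambda)\cdot f_\lambda-\nabla\big[\Theta_z(t,x,z_\lambda)\big]:\mathbb H_\lambda\Big)\dx\dt=0 .
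\end{equation}
As $\lambda\to0$, only the last term needs attention. Its first factor converges in $L^2$ and vanishes unless $(\sigma^2)_\lambda\le C_\Theta$. On that set the Cauchy--Schwarz inequality gives
\[
|\mathbb H_\lambda|^2\le\big((1+\sigma)^2\big)_\lambda\,(G^2)_\lambda\le2(1+C_\Theta)(G^2)_\lambda .
\]
The products are thus uniformly integrable, and they converge in measure. Hence \eqref{r2} holds without mollification.

Now add the integral of $\Div\big(\vj\,\chi(\vr)\vb(\vU)\cdot\vph\big)$, which is zero, and expand it by the chain rule for Sobolev functions. Using \eqref{p4} and \eqref{p11}, the space-time integrand becomes
\[
\sigma\chi\vb\cdot D_t\vph+\sigma\chi'D_t\vr\ \vb\cdot\vph-\sigma D_t\vW\cdot\vPs-\GG:\nabla(\sigma\vPs)-\sigma(\vc g-\vu\cdot\nabla\vu)\cdot\vPs .
\]
Inserting \eqref{p6} and \eqref{p10} gives \eqref{r1}.
\end{proof}

\section{Singular limits}\label{s}

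Let $(\vr_\ep,\vu_\ep)$ be the solutions from Theorem \ref{T2}. Fix $\omega\in C_c^\infty(-2,2)$ with $0\le\omega\le1$ and $\omega=1$ on $[-1,1]$. For integers $L\ge1$ we use the truncations
\[
\chi_L(\vr)=\omega(L^{-3}\log\vr),\qquad \vb_L(\vU)=\omega(|\vU|/L)\,\vU ,
\]
with $\chi_L(0)=0$. The matrix $\vb_L'$ is symmetric, and
\begin{equation}\label{s0}
|\vr\chi_L'(\vr)|\le CL^{-3},\qquad |\vb_L(\vU)|\le\min\{|\vU|,2L\},\qquad |\vb_L'|\le C,\qquad |\vb_L''|\le C/L .
\end{equation}
We first let $\ep\to0$ along a subsequence, and then $L\to\infty$.

\subsection{Penalization limit}

\subsubsection{Convergence of the density}

By \eqref{p2}, \eqref{p13} and H\"older's inequality, the solid part loses its mass:
\begin{equation}\label{s1}
\operatorname*{ess\,sup}_{t\in(0,T)}\int_{B\setminus\Omega_t}\sigma_\ep\dx\le C\ep^{1-1/\gamma}.
\end{equation}
In $Q_T$ we have $\sigma_\ep=\vr_\ep$ and $\sigma_\ep|\vw_\ep|^2=4|\nabla\sqrt{\vr_\ep}|^2$. Let $I\times O\Subset Q_T$, where $O$ is a ball. Then $\vr_\ep$ is bounded in $L^\infty(I;W^{1,1}(O))$, and $\partial_t\vr_\ep$ is bounded in $L^\infty(I;H^{-3}(O))$. The compactness lemma and the bound in $L^\gamma$ give
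\begin{equation}\label{s2}
\vr_\ep\to\vr\quad\mbox{in }L^1(Q_T)\mbox{ and a.e.}
\end{equation}
We may also assume that, weakly in $L^2(Q_T)$,
\begin{equation}\label{s3}
\nabla\sqrt{\vr_\ep}\to\nabla\sqrt\vr,\qquad \nabla\vr_\ep^{\gamma/2}\to\nabla\vr^{\gamma/2},\qquad \sqrt{\vr_\ep}\,\nabla\vu_\ep\to\widetilde\TT .
\end{equation}
We set $\TT=1_{\{\vr>0\}}\widetilde\TT$.

\subsubsection{Pointwise convergence of the velocity}

For fixed $L$, the sequence $\vr_\ep\chi_L(\vr_\ep)\vb_L(\vU_\ep)$ is bounded in $L^2(I;H^1(O))$. Take $\vph$ supported in $I\times O$ in \eqref{r1}. There $m=1$ and $b=k=0$. By \eqref{p13}, every term that does not contain $\partial_t\vph$ is the product of $\vph$ or $\nabla\vph$ with a function bounded in $L^1(I\times O)$. The time derivative of our sequence is therefore bounded in $L^1(I;H^{-3}(O))$. By compactness and a diagonal argument, the sequence converges in measure on $Q_T$ for every $L$.

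Let $\theta\in(0,1)$, and let $L$ be so large that $\chi_L=1$ on $[\theta/2,2/\theta]$. By \eqref{s2}, $\vb_L(\vU_\ep)$ converges in measure on $\{\theta<\vr<1/\theta\}$. On the other hand,
\[
\big|\{\vr_\ep>\theta/2,\ \vb_L(\vU_\ep)\ne\vU_\ep\}\cap Q_T\big|\le\frac C{\theta L^2}.
\]
Since $L$ is arbitrarily large, $\vU_\ep$ is a Cauchy sequence in measure on $\{\theta<\vr<1/\theta\}$. For a further subsequence,
\begin{equation}\label{s4}
\vu_\ep\to\vu\quad\mbox{a.e. on }\{\vr>0\}.
\end{equation}
We put $\vu=0$ on $\{\vr=0\}$. Lower semicontinuity gives \eqref{m1}.

Furthermore, $\vr_\ep\vu_\ep\to\vr\vu$ in $L^1(Q_T)$. On $\{\vr>0\}$ this follows from Vitali's theorem. On $\{\vr=0\}$ it follows from $\sqrt{\vr_\ep}\to0$ in $L^2$. By \eqref{s1}, $\sigma_\ep$ and $\vj_\ep$ tend to zero in $L^1$ outside $Q_T$, so \eqref{p4} yields \eqref{m4}.

\subsubsection{Fundamental lemma}

The next lemma identifies the limits of truncated quantities, both in the fluid and in the boundary layer.

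\begin{Lemma}\label{L2}
Let $H(t,x,\vr,\vu)$ be smooth, with compact support in $[0,T]\times B\times(0,\infty)\times\R^d$, and extended by zero to $\vr=0$. Put $H_\ep=H(t,x,\vr_\ep,\vu_\ep)$ and $\overline H=H(t,x,\vr,\vu)$. Then $H_\ep\to\overline H$ boundedly a.e.\ in $Q_T$,
\begin{equation}\label{s5}
\nabla\overline H=\partial_xH+2\sqrt\vr\,\partial_\vr H\,\nabla\sqrt\vr+\vr^{-1/2}\,\TT^t\partial_{\vu}H\in L^2(Q_T),
\end{equation}
and for every $\tau\in[0,T]$
\begin{equation}\label{s6}
\int_0^\tau\!\!\int_Bmb\,H_\ep\dx\dt\to\int_0^\tau\!\!\int_{\Gamma_t}\overline H\dS\dt .
\end{equation}
\end{Lemma}

\begin{proof}
The first claim follows from \eqref{s2} and \eqref{s4}, because $H$ vanishes for small densities. Formula \eqref{s5} holds for $H_\ep$, with $\sqrt{\vr_\ep}\,\nabla\vu_\ep$ in place of $\TT$. Its coefficients converge by the first claim. By \eqref{s3}, $\nabla H_\ep$ converges weakly in $L^2(Q_T)$ to the right-hand side of \eqref{s5}, which proves that formula.

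By \eqref{p3}, the left-hand side of \eqref{s6} equals $\int_0^\tau\!\int_Bm\Div(H_\ep\vn)\dx\dt$. Estimate \eqref{p13} gives $\int_0^T\!\int_Bm|\nabla H_\ep|^2\dx\dt\le C_H$. In view of \eqref{p2}, the solid part contributes $O(\sqrt\ep)$. The fluid part tends to $\int_0^\tau\!\int_{\Omega_t}\Div(\overline H\vn)\dx\dt$, and Gauss' theorem concludes the proof.
\end{proof}

\subsubsection{The limit in the renormalized equation}

Fix $L$ and a test function $\vph$ as in \eqref{m6}. We examine \eqref{r1} with $\chi=\chi_L$ and $\vb=\vb_L$. Constants may now depend on $\vph$.

\emph{Inertia and pressure.} Consider the left-hand side of \eqref{r1} and the terms with $D_t\vW$ and $\nabla p_\delta$. Their solid parts tend to zero by \eqref{p2} and \eqref{p13}. Their fluid parts converge by the choice of the initial data, Lemma \ref{L2} and \eqref{s3}. Here we use that $p_\delta'\to p'$ uniformly on the support of $\chi_L$.

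\emph{Viscosity.} By \eqref{s0},
\[
\big|\nabla\vPs_\ep-\chi_L(\vr_\ep)\vb_L'(\vU_\ep)\nabla\vph\big|\le\frac CL\big(|\nabla\vU_\ep|+|\vw_\ep|\big).
\]
By \eqref{p13}, this difference contributes at most $C/L$. By \eqref{s1}, \eqref{s3} and Lemma \ref{L2}, the rest converges to the integral of $\sqrt\vr\,\chi_L(\vr)\TT^s:(\vb_L'(\vU)\nabla\vph)$ over $Q_T$.

\emph{The term with $\chi_L'$.} It vanishes unless $|\vU_\ep|\le2L$. By \eqref{s0}, \eqref{e9} and \eqref{p13}, it is bounded by
\[
\frac CL\int_0^T\!\!\int_B\sigma_\ep\big(|\nabla\vu_\ep|+b\big)\dx\dt\le\frac CL .
\]

\emph{Artificial terms.} We have $|\nabla(\sigma_\ep\vPs_\ep)|\le C_L\big(\ep^{-1}+\sqrt{\sigma_\ep}\,|\nabla\vu_\ep|+\sqrt{\sigma_\ep}\,|\vw_\ep|\big)$. Hence \eqref{p13} and \eqref{p7} give
\[
\int_0^T|\mathcal A(\vPs_\ep)|\dt\le C_L\sqrt\delta/\ep\le C_L\,\ep .
\]

\emph{Penalty.} The radial form of $\vb_L$ gives
\[
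\vn\cdot\vb_L'(\vU)\vph=\omega\Big(\frac{|\vU|}L\Big)\,\vph\cdot\vn+\frac1L\,\omega'\Big(\frac{|\vU|}L\Big)\frac{\vU\cdot\vph}{|\vU|}\;\vU\cdot\vn .
\]
On the support of $k$ we have $|\vph\cdot\vn|\le C\ep$ by \eqref{m6}, and $\ep^2k\le C$. Therefore
\begin{align*}
\Big|\int_0^T\!\!\int_B\sigma_\ep k(\vU_\ep\cdot\vn)\,\vn\cdot\vPs_\ep\dx\dt\Big|
&\le C\int_0^T\!\!\int_B\sigma_\ep k\Big(\ep|\vU_\ep\cdot\vn|+\frac{|\vU_\ep\cdot\vn|^2}L\Big)\dx\dt\\
&\le C\Big(\int_0^T\!\!\int_{B\setminus\Omega_t}\sigma_\ep\dx\dt\Big)^{1/2}+\frac CL .
\end{align*}
The first term on the right tends to zero by \eqref{s1}.

\emph{Friction.} This term has the form treated in \eqref{s6}, with $H=\vr\chi_L(\vr)h_L$ and
\begin{equation}\label{s7}
h_L(t,x,\vu)=\zeta\,\Pi(\vu-\vV)\cdot\vb_L'(\vu-\vW)\vph .
\end{equation}

Altogether, writing $\chi_L$, $\vb_L$, $\vb_L'$, $h_L$ for their values at the limit $(\vr,\vu)$, we have proved that
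\begin{multline}\label{s8}
\Big|\int_0^T\!\!\int_{\Omega_t}\chi_L\Big(\vr\vb_L\cdot D_t\vph-\sqrt\vr\,\TT^s:(\vb_L'\nabla\vph)-\big(\nabla p(\vr)+\vr D_t\vW\big)\cdot\vb_L'\vph\Big)\dx\dt\\
-\int_0^T\!\!\int_{\Gamma_t}\vr\chi_Lh_L\dS\dt+\int_{\Omega_0}\vr_0\chi_L(\vr_0)\,\vb_L\big(\vu_0-\vW(0,\cdot)\big)\cdot\vph(0,\cdot)\dx\Big|\le\frac CL .
\end{multline}

\subsection{Removing the truncation}

\begin{Lemma}\label{L3}
Let $h(t,x,\vu)$ be affine in $\vu$ with smooth coefficients. Let $h_L(t,x,\vu)$ be smooth, compactly supported in $\vu$, and equal to $h$ for $|\vu-\vW|<L$. Assume that, uniformly in $L$,
\[
|h_L|+|\partial_xh_L|\le C(1+|\vu|),\qquad |\partial_{\vu}h_L|\le C .
\]
Then $\vr\chi_L(\vr)h_L\to\vr h$ in $L^1(0,T;W^{1,1}(\Omega_t))$ as $L\to\infty$. In particular, the traces converge in $L^1(0,T;L^1(\Gamma_t))$. Moreover, \eqref{m2} holds.
\end{Lemma}

\begin{proof}
Convergence in $L^1(Q_T)$ follows by dominated convergence. By \eqref{s5},
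\[
\nabla(\vr\chi_Lh_L)=\vr\chi_L\,\partial_xh_L+2(\chi_L+\vr\chi_L')\sqrt\vr\,h_L\nabla\sqrt\vr+\sqrt\vr\,\chi_L\TT^t\partial_{\vu}h_L .
\]
The right-hand side is dominated by the integrable function
\[
C\sqrt\vr\,(1+|\vu|)\big(\sqrt\vr+|\nabla\sqrt\vr|\big)+C\sqrt\vr\,|\TT| ,
\]
and it converges a.e.\ to $\vr\,\partial_xh+2\sqrt\vr\,h\nabla\sqrt\vr+\sqrt\vr\,\TT^t\partial_{\vu}h$. The choice $h_L=\omega(|\vu-\vW|/L)\,u_i$ gives \eqref{m2}.
\end{proof}

By \eqref{m2} and \eqref{m4}, we have $\vr\in W^{1,1}(Q_T)$ and $\partial_t\vr+\Div(\vr\vu)=0$ a.e. The normal velocity of $\Gamma_t$ is $\vV\cdot\vn$, and the test functions in \eqref{m4} need not vanish there. Integrating \eqref{m4} by parts, we obtain \eqref{m3}.

Now let $L\to\infty$ in \eqref{s8}. The functions \eqref{s7} satisfy the assumptions of Lemma \ref{L3} by \eqref{s0}, and $\Pi\vph=\vph$ on $\Gamma_t$. The volume integrals converge by dominated convergence, since $\vr|\vu|^2$ and $\nabla p(\vr)=2a\vr^{\gamma/2}\nabla\vr^{\gamma/2}$ are integrable and vanish on $\{\vr=0\}$. We arrive at
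\begin{multline*}
\int_0^T\!\!\int_{\Omega_t}\Big(\vr(\vu-\vW)\cdot D_t\vph-\vr D_t\vW\cdot\vph-\sqrt\vr\,\TT^s:\nabla\vph-\nabla p(\vr)\cdot\vph\Big)\dx\dt\\
-\int_0^T\!\!\int_{\Gamma_t}\zeta(\vr\vu-\vr\vV)\cdot\vph\dS\dt+\int_{\Omega_0}\vr_0\big(\vu_0-\vW(0,\cdot)\big)\cdot\vph(0,\cdot)\dx=0 .
\end{multline*}
Adding \eqref{m4} with $\varphi=\vW\cdot\vph$ removes all terms containing $\vW$. Since $\vph\cdot\vn=0$, the pressure term can be integrated by parts without a boundary contribution. This is \eqref{m5} with $2\mu=1$, so $(\vr,\vu)$ is a weak solution.

\subsection{Energy inequality}

Let $\vV=0$. By \eqref{p7} and the choice of the data, the right-hand side of \eqref{p14} converges to that of \eqref{m7}. For a.a.\ $\tau$, the energy at time $\tau$ is handled by \eqref{s2}, \eqref{s4} and Fatou's lemma. The viscous dissipation is lower semicontinuous by \eqref{s3}.

For the friction, let $\vps$ be any smooth vector field. Then
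\[
|\vY_\ep|^2\ge\chi_L(\vr_\ep)\,\omega(|\vu_\ep|/L)\,\big(2\Pi\vu_\ep\cdot\vps-|\vps|^2\big).
\]
Applying \eqref{s6}, then Lemma \ref{L3} and \eqref{m3}, we find
\[
\liminf_{\ep\to0}\int_0^\tau\!\!\int_B\zeta\sigma_\ep b|\vY_\ep|^2\dx\dt\ge\int_0^\tau\!\!\int_{\Gamma_0}\zeta\big(2\vr\vu\cdot\vps-\vr|\vps|^2\big)\dS\dt .
\]
By approximation this holds for every bounded measurable $\vps$ on $(0,\tau)\times\Gamma_0$. The supremum of the right-hand side over such $\vps$ is the boundary integral in \eqref{m7}. Theorem \ref{T1} is proved.

\section{Discussion}\label{d}

The coefficient $\zeta$ may be a smooth, symmetric, positive definite matrix. It suffices to replace $\zeta\vY$ by $\Pi\zeta\vY$ throughout. On a fixed uniformly convex domain, taking the tangential part of $\zeta$ to be $2\mu$ times the shape operator gives the vorticity condition $\vr\,(\mathbb A\vu)\vn=0$.

Positivity of the friction enters only in the choice $\kappa C_0\le\underline\zeta/2$, which absorbs the curvature term in \eqref{e5}. The constant in \eqref{e6}, on the other hand, grows with $\zeta$. Our bounds thus degenerate both as $\zeta\to0$ and as $\zeta\to\infty$, and the theorem covers neither complete slip nor the no-slip condition. Nonlinear viscosity laws are not covered either, since the Galerkin scheme uses the linearity of $\sigma\nabla\log\sigma$ in $\sigma$.

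The proof does not need strong convergence of $\sqrt{\vr_\ep}\,\vu_\ep$ in $L^2$. For this reason no additional moment of the initial velocity and no upper bound on $\gamma$ are required. For a moving wall, however, the work of the boundary contains a term quadratic in $\sqrt\vr\,\vu$. In that case we obtain the finiteness of the energy, the entropy and the dissipation stated in \eqref{m1} and \eqref{m2}, but we do not claim an exact analogue of \eqref{m7}.

\end{document}
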